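# A Multiscale Schwartz–Zippel Lemma, and the Probabilistic Degree of OR over the Reals

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove a Schwartz–Zippel lemma for real polynomials on $\{0,1\}^n$ that holds at all input densities simultaneously. If $q$ has degree $d$ and $q(0)\neq 0$, then the product, over all $j\ge 1$, of the probability that $q$ is nonzero at a random input of density $2^{-j}$ is at least $e^{-O(d)}$.

As an application, we show that the $\epsilon$-error probabilistic degree of the $n$-bit OR function over the reals is $\Theta\big(\log\frac1\epsilon\cdot\log\frac{2n}{\log(1/\epsilon)}\big)$ for all $2^{-n}\le\epsilon\le 1/3$. For constant error this is $\Theta(\log n)$, so the constructions of Beigel, Reingold and Spielman and of Tarui are optimal. The previous lower bound was $(\log n)^{1/2-o(1)}$. We also show that no real polynomial of degree at most $\sqrt n/10$ equals parity on more than half of the cube. This degree bound is optimal up to a constant factor.

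# 1 Introduction

An *$\epsilon$-error probabilistic polynomial* for $f:\{0,1\}^n\to\{0,1\}$ is a random real polynomial $\mathbf p$ such that $\Pr[\mathbf p(x)\ne f(x)]\le\epsilon$ for every $x\in\{0,1\}^n$. The *probabilistic degree* $\mathrm{pdeg}_\epsilon(f)$ is the least $d$ for which some such $\mathbf p$ always has degree at most $d$. The notion goes back to Razborov [Raz87], who worked over finite fields. Its real version underlies circuit lower bounds [ABFR94] and the theorem that polylogarithmic independence fools $\mathsf{AC}^0$ [Bra10].

These applications start from a probabilistic polynomial for OR. Beigel, Reingold and Spielman [BRS91] and Tarui [Tar93] showed that $\mathrm{pdeg}_{1/3}(\mathrm{OR}_n)=O(\log n)$, and it has been open whether this is optimal; see [MNV16, HS19, BHMS18, SV21]. To our knowledge the best lower bound is $(\log n)^{1/2-o(1)}$, due to Harsha and Srinivasan [HS19]. Over $\mathbb F_2$ constant degree suffices, so any growing lower bound must use something about the field.

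The known constructions treat the densities $1/2,1/4,\ldots,1/n$ separately and spend a constant amount of degree on each. The question is whether a polynomial can do better by making the same degree serve many densities. We show that it cannot.

## 1.1 Our results

**A Schwartz–Zippel lemma for all densities.** Let $\mu_t$ be the distribution on $\{0,1\}^n$ whose bits are independent and equal $1$ with probability $t$. The Schwartz–Zippel lemma for the cube says that a nonzero multilinear polynomial of degree $d$ is nonzero with probability at least $2^{-d}$ under $\mu_{1/2}$. Our main result is that a single loss of this order pays for all densities together.

**Theorem 1.** *Let $q:\{0,1\}^n\to\mathbb R$ be a polynomial of degree at most $d$ with $q(0)\ne0$. Then*
$$\prod_{j=1}^{\infty}\ \Pr_{x\sim\mu_{2^{-j}}}[q(x)\ne0]\ \ge\ e^{-Cd},$$
*where $C$ is an absolute constant. One may take $C=7800$.*

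**Application: The probabilistic degree of OR.** Theorem 1 determines the probabilistic degree of OR up to a constant factor, for the whole range of errors.

**Theorem 2.** *For all $n$ and all $2^{-n}\le\epsilon\le1/3$,*
$$\mathrm{pdeg}_\epsilon(\mathrm{OR}_n)=\Theta\Big(\log\frac1\epsilon\cdot\log\frac{2n}{\log(1/\epsilon)}\Big).$$
*In particular, $\mathrm{pdeg}_{1/3}(\mathrm{OR}_n)=\Theta(\log n)$.*

The lower bound is our contribution. The upper bound in this form is due to Bhandari, Harsha, Molli and Srinivasan [BHMS18]. They also proved a lower bound for the special case in which $1-\mathbf p$ is always a product of affine forms. That bound falls short of the upper bound $D$ by a factor polylogarithmic in $D$, so Theorem 2 is an improvement even in their special case.

Srinivasan and Venkitesh [SV21] showed that if $\mathrm{pdeg}_{1/3}(\mathrm{OR}_n)=(\log n)^{c\pm o(1)}$, then the least probabilistic degree of a Boolean function depending on all of its $n$ variables is $(\log n)^{c/(c+1)\pm o(1)}$. By Theorem 2, this least degree is $(\log n)^{1/2\pm o(1)}$.

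**Application: Agreement with parity.** Razborov and Viola [RV13] proved that for large $n$, a real polynomial of degree at most $\frac12\log\log n$ equals parity on at most half of the inputs. The degree was raised to $\log n/(15\log\log n)$ in [MNV16], and to $c\log n$ for every $c<1/2$ in [Gre26]. One of our lemmas leads to the right order of growth.

**Theorem 3.** *If $p:\{0,1\}^n\to\mathbb R$ has degree at most $\sqrt n/10$, then $p(x)=(-1)^{x_1+\cdots+x_n}$ for at most half of all $x$.*

Degree $2\sqrt n$ is enough for agreement on three quarters of the inputs, by interpolation on the Hamming weights within $\sqrt n$ of $n/2$.

**Techniques.** The plan of the proof resembles that of the regularity lemma of Diakonikolas, Servedio, Tan and Wan [DSTW09]. Their argument restricts a polynomial repeatedly and exploits a dichotomy. As long as a few "head" variables matter, a bounded quantity (the remaining influence) decreases. Once no such variables are left, the polynomial is regular and hence anti-concentrated. Their lemma itself loses factors exponential in $d$, which we cannot afford at each density. We set up a similar dichotomy for a different measure of regularity, defined from the set of monomials, and we let the degree play the role of the bounded quantity.

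We lower the density by repeatedly setting a random half of the variables to $0$, and show the following.

- The irregularities of the resulting polynomials sum to $O(d)$ in expectation (Section 2.1).
- A random restriction that leaves a $\delta$ fraction of the variables free increases the probability of being nonzero by a factor of at most $e^{O(d\delta^{1/3})}$ (Section 2.2). This is the step that fails over $\mathbb F_2$.
- A polynomial of irregularity $\tau$ is nonzero with probability at least $e^{-O(\tau)}$, whatever its degree (Section 2.3). To prove this we group the variables into geometric scales, a step that resembles the bucketing argument of [DSTW09], and apply the restriction bound once per scale.

**Related Work.** Meka, Nguyen and Vu [MNV16] used a regularity lemma of the type in [DSTW09] to prove polynomial Littlewood–Offord inequalities, and deduced a lower bound of roughly $\log\log n$ for OR. The argument of [HS19] uses these inequalities to lower the degree by one while lowering the density by a factor at least exponential in $d$. It therefore stops near $\sqrt{\log n}$. The exponential factor in those inequalities is necessary (see [MNV16, Gre26]).

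The dimension counts in Section 2.2 belong to Smolensky's Hilbert function method [Smo93]. The idea of playing such counts against Frobenius norms over $\mathbb R$ is taken from the recent solution of the polynomial Littlewood–Offord problem, written up by Grebennikov [Gre26], who attributes the argument to GPT-6 Pro. Related ideas prove the asymptotic Gotsman–Linial conjecture [Ope26]. Those works bound total influence, and the restriction lemma of Kabanets, Kane and Lu [KKL17] also has an additive error. We need a multiplicative bound that stays useful when the support is exponentially small. The calculation in Lemma 5 is a second-moment bound for a planted distribution, of the kind used for the spread lemma in [MNSZ22].

Our proofs of Theorems 1–3 do not rely on any of these results.

## 1.2 Preliminaries

Logarithms are base $2$ unless written $\ln$. We identify a function on $\{0,1\}^n$ with its multilinear polynomial $q=\sum_S c_Sx^S$, where $x^S=\prod_{i\in S}x_i$. We call $S$ a *monomial of $q$* if $c_S\ne0$. The *support* of $q$ is $\mathrm{supp}(q)=\{x:q(x)\neq0\}$. We write $\mu=\mu_{1/2}$, and $x\oplus S$ for $x$ with the bits in $S$ flipped. Expectations and inner products of functions on the cube are taken under $\mu$.

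Let $V_k$ be the space of functions of degree at most $k$. It is $\{0\}$ for $k<0$ and contains all functions for $k\ge n$. The characters $\chi_S(x)=(-1)^{\sum_{i\in S}x_i}$ with $|S|\le k$ form an orthonormal basis of $V_k$. Let $\Pi_k$ be the orthogonal projection onto $V_k$, and let $\nu_k=2^{-n}\dim V_k$.

We regard operators as matrices indexed by points of the cube, with Frobenius norm $\|\cdot\|_F$. Every diagonal entry of $\Pi_k$ equals $\nu_k$. For $0<\lambda<1$ the noise operator is defined by $T_\lambda\chi_S=\lambda^{|S|}\chi_S$. If $x$ and $y$ are at Hamming distance $h$, then
$$T_\lambda(x,y)=\Big(\frac{1+\lambda}2\Big)^{n-h}\Big(\frac{1-\lambda}2\Big)^{h}.$$

Three elementary facts (Facts 8–10) are collected in Appendix A.

# 2 Main Result: a multiscale Schwartz–Zippel lemma

We start with our measure of regularity. Give each variable $i$ an independent uniform *label* $u_i\in(0,1]$, and put
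$$R_j=\{i:u_i\le2^{-j}\},\qquad j=0,1,2,\ldots$$
Thus $R_0$ contains all the variables, and $R_{j+1}$ keeps each element of $R_j$ with probability $1/2$. The variables with large labels are the first to be discarded, and we think of them as the head.

**Definition 1.** *Let $q$ be a nonzero polynomial. The* score *of a set $S$ of variables is $\sum_{i\in S}(2-u_i^{1/4})$. The* leading monomial *$S^*$ is the monomial of $q$ with the largest score; it is unique with probability $1$. The* head weight *and the* irregularity *of $q$ are*
$$w(q,u)=\sum_{i\in S^*}u_i^{1/4}\qquad\text{and}\qquad \mathrm{irr}(q)=\mathbf E_u[w(q,u)].$$

For example, a single monomial of degree $d$ has irregularity $4d/5$. An affine function depending on $b$ variables has irregularity $\Theta(b^{-1/4})$. We will use the fact that every variable contributes between $1$ and $2$ to a score.

## 2.1 Few densities are irregular

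Let $q_j$ be the polynomial on $\{0,1\}^{R_j}$ obtained from $q$ by setting the variables outside $R_j$ to $0$. If $q(0)\neq0$ then every $q_j$ is nonzero. The following is our regularity lemma. It implies that, in expectation, at most $13d/\tau$ of the polynomials $q_j$ have irregularity above $\tau$.

**Lemma 1.** *If $q$ has degree at most $d$ and $q(0)\ne0$, then $\sum_{j\ge0}\mathbf E[\mathrm{irr}(q_j)]\le13d$.*

*Proof.* Give the variables of $q_j$ the rescaled labels $2^ju_i$. Let $S_j$ be the leading monomial of $q_j$ under these labels, let $\Phi_j\geq 0$ be its score, and let $w_j$ be the head weight. Conditioned on $R_j$, the rescaled labels are independent and uniform on $(0,1]$. Hence $\mathbf E[w_j]=\mathbf E[\mathrm{irr}(q_j)]$.

For $j\ge1$, the set $S_j$ is also a monomial of $q_{j-1}$, where its labels are half as large. Therefore
$$\Phi_{j-1}\ge\Phi_j+(1-2^{-1/4})\,w_j.$$
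Summing over $j\geq 1$ and adding the term $w_0$ gives
$$(1-2^{-1/4})\sum_{j\ge0}w_j\le w_0+\Phi_0=2|S_0|\le2d.$$
The lemma follows because $2/(1-2^{-1/4})<13$. $\square$

## 2.2 Supports under random restrictions

For $Y\subseteq\{0,1\}^n$ and $A\subseteq[n]$, let
$$Y^A=\{x:\ x\oplus S\in Y\text{ for some }S\subseteq A\}.$$
If $Y=\mathrm{supp}(q)$, then $\mu(Y^A)$ is the probability that $q$ does not become the zero polynomial when the variables outside $A$ are fixed at random. This subsection is devoted to the following bound.

**Lemma 2.** *Let $Y$ be the support of a polynomial of degree at most $d$, and let $0<\delta\le1$. Let $A$ be a random set containing each coordinate independently, each with its own probability of at most $\delta$. Then*
$$\mathbf E_A[\mu(Y^A)]\le\exp(14\,d\,\delta^{1/3})\cdot\mu(Y).$$

Here is the idea. We show that a distribution supported on $Y$ cannot be spread by a little noise over a set much larger than $Y$ (Lemma 4). We then build a distribution on $Y$ by moving each point of $Y^A$ into $Y$, and show that a little noise conceals the move (Lemma 5).

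We may take $d$ to be an integer. The first step is a dimension count. Let $h_Y(k)$ be the dimension of the space of restrictions to $Y$ of functions in $V_k$. Let $F_Y$ be the space of functions vanishing outside $Y$, and let $P_Y$ be the orthogonal projection onto it. Then $h_Y(k)=\mathrm{rank}(P_Y\Pi_k)=\mathrm{rank}(\Pi_kP_Y)$. The left inequality below is known to hold for every set $Y$; see [NW15].

**Lemma 3.** *If $Y=\mathrm{supp}(q)$ and $q$ has degree at most $d$, then for every integer $k$,*
$$\nu_k|Y|\le h_Y(k)=\dim(qV_k)\le\nu_{k+d}|Y|.$$

*Proof.* We have $\mathrm{tr}(P_Y\Pi_k)=\nu_k|Y|$, so the left inequality follows from Fact 8. A function $v\in V_k$ satisfies $qv=0$ exactly when it vanishes on $Y$, which gives the equality. Finally $qV_k\subseteq F_Y\cap V_{k+d}$, and by Fact 8 this intersection has dimension at most $\mathrm{tr}(P_Y\Pi_{k+d})=\nu_{k+d}|Y|$. $\square$

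**Lemma 4.** *Let $Y$ be the support of a polynomial of degree at most $d$. Let $s>0$ and $\rho=1/\cosh s$. Then every $g\in F_Y$ satisfies*
$$\mathbf E[g]^2\le e^{2sd}\,\mu(Y)\,\langle g,T_\rho g\rangle.$$

*Proof.* Put $\lambda=e^{-s}$, so that $\rho=2\lambda/(1+\lambda^2)$, and put $c=\big(\frac{1+\lambda^2}{2}\big)^n$. We use three identities:
$$T_{\lambda^2}(x,x)=c,\qquad T_\lambda(x,y)^2=c\,T_\rho(x,y),\qquad T_{\lambda^2}=(1-\lambda^2)\sum_{k\ge0}\lambda^{2k}\Pi_k.\tag{1}$$
The first two can be checked one coordinate at a time, and the third on each character. The first and third together give $c=(1-\lambda^2)\sum_{k\ge0}\lambda^{2k}\nu_k$.

Let $P$ be the orthogonal projection onto the subspace $T_{\sqrt\lambda}F_Y$. The operator $T_{\sqrt\lambda}$ is invertible and commutes with $\Pi_k$, so
$$\mathrm{rank}(\Pi_kP)=\dim(\Pi_kT_{\sqrt\lambda}F_Y)=\dim(\Pi_kF_Y)=h_Y(k).$$
Fact 8 and Lemma 3 now give $\mathrm{tr}(\Pi_kP)\le\nu_{k+d}|Y|$. By (1),
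$$\|T_\lambda P\|_F^2=\mathrm{tr}(T_{\lambda^2}P)\le|Y|\,(1-\lambda^2)\sum_{k\ge0}\lambda^{2k}\nu_{k+d}\le\lambda^{-2d}\,c\,|Y|.\tag{2}$$

Let $G$ be the diagonal matrix with entries $g(x)$, and let $H=T_{\sqrt\lambda}\,G\,T_{\sqrt\lambda}$. The range of $G$ lies in $F_Y$, so $PH=H$. Using (1) again,
$$\mathrm{tr}(T_\lambda PH)=\mathrm{tr}(GT_{\lambda^2})=c\,2^n\,\mathbf E[g]$$
and
$$\|H\|_F^2=\mathrm{tr}(GT_\lambda GT_\lambda)=\sum_{x,y}g(x)g(y)T_\lambda(x,y)^2=c\,2^n\langle g,T_\rho g\rangle.$$
By Cauchy–Schwarz, $\mathrm{tr}(T_\lambda PH)^2\le\|T_\lambda P\|_F^2\,\|H\|_F^2$. Substituting (2) and the last two displays, and dividing by $c^24^n$, proves the lemma. $\square$

**Lemma 5.** *In the setting of Lemma 2, put $a=\mathbf E_A[\mu(Y^A)]$, $s=\delta^{1/3}$ and $\rho=1/\cosh s$. There is a function $g\in F_Y$ with $\mathbf E[g]=a$ and $\langle g,T_\rho g\rangle\le e^{12sd}\,a$.*

*Proof.* Suppose $x\in Y^A$. By Fact 9, applied to the subcube through $x$ with free coordinates $A$, there is a set $S(x,A)\subseteq A$ of size at most $d$ with $x\oplus S(x,A)\in Y$. Fix one such set for each pair $(x,A)$ with $x\in Y^A$, and define
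$$g(y)=\sum_x\Pr_A\big[x\in Y^A\text{ and }x\oplus S(x,A)=y\big].$$
Then $g\in F_Y$ and $\mathbf E[g]=a$.

Write $T=T_{\sqrt\rho}$, so that $\langle g,T_\rho g\rangle=\mathbf E[(Tg)^2]$. The kernel $T$ flips each bit with probability $\eta=(1-\sqrt\rho)/2$. Since $s\le 1$, we have $\sqrt\rho\le(1+s^2/2)^{-1/2}\le1-s^2/6$. Thus $s^2/12\le\eta\le1/2$. Define
$$L_x(z)=\mathbf E_A\Big[\mathbf 1[x\in Y^A]\cdot\frac{T(x\oplus S(x,A),z)}{T(x,z)}\Big].$$
Then $Tg(z)=\sum_xT(x,z)L_x(z)$. As $\sum_xT(x,z)=1$, Jensen's inequality gives
$$\mathbf E[(Tg)^2]\le2^{-n}\sum_x\sum_zT(x,z)L_x(z)^2.\tag{3}$$

For any two sets $S$ and $S'$,
$$\sum_z\frac{T(x\oplus S,z)\,T(x\oplus S',z)}{T(x,z)}=\kappa^{|S\cap S'|},\qquad\text{where }\ \kappa=\frac{(1-\eta)^2}\eta+\frac{\eta^2}{1-\eta}.$$
Indeed, the sum factors over coordinates. A coordinate in $S\cap S'$ contributes $\kappa$, and every other coordinate contributes $1$. Also $\kappa=\frac1\eta+\frac1{1-\eta}-3$, so $1\le\kappa\le1/\eta\le12/s^2$.

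Expand $L_x(z)^2$ using an independent copy $A'$ of $A$. Since $S(x,A')\subseteq A'$, we get
$$\sum_zT(x,z)L_x(z)^2\le\mathbf E_A\Big[\mathbf 1[x\in Y^A]\cdot\mathbf E_{A'}\big[\kappa^{|S(x,A)\cap A'|}\big]\Big]\le\Pr_A[x\in Y^A]\cdot(1+\delta\kappa)^d.$$
Here $\delta\kappa\le12s$. Substituting into (3) completes the proof. $\square$

*Proof of Lemma 2.* Applying Lemma 4 to the function of Lemma 5 gives $a^2\le e^{2sd}\mu(Y)\cdot e^{12sd}a$. Hence $a\le e^{14sd}\mu(Y)$. $\square$

## 2.3 Regular polynomials rarely vanish

The next lemma is the Schwartz–Zippel bound with the degree replaced by the irregularity.

**Lemma 6.** *Every nonzero polynomial $q:\{0,1\}^n\to\mathbb R$ satisfies $\mu(\mathrm{supp}(q))\ge\exp(-600\,\mathrm{irr}(q))$.*

We first prove a version with a threshold in place of the expectation.

**Claim 7.** *For every nonzero $q$ and every $\tau>0$, we have $\mu(\mathrm{supp}(q))\ge e^{-600\tau}\,\Pr_u[w(q,u)\le\tau]$.*

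*Proof.* We extract coefficients of $q$ one layer of variables at a time, beginning with the smallest labels. Lemma 2 bounds the cost of each step. The early steps are cheap because their layers are sparse, and the late steps are cheap because little degree remains.

For a set $R$ of variables, write
$$q=\sum_{S\subseteq R}x^S\,q_{R,S},$$
where $q_{R,S}$ does not involve the variables of $R$. We regard each $q_{R,S}$ as a function on the whole cube. Put $\Delta_\ell=2\tau\,2^{\ell/4}$. Call a set $S\subseteq R_\ell$ *$\ell$-admissible* if
$$\deg\big(q_{R_m,\,S\cap R_m}\big)\le\Delta_m\qquad\text{for all }m\ge\ell.$$
Let $Y_\ell$ be the union of $\mathrm{supp}(q_{R_\ell,S})$ over all $\ell$-admissible $S$. This set is determined by $R_\ell,R_{\ell+1},\ldots$. By Fact 10 it is the support of a single, possibly zero, polynomial of degree at most $\Delta_\ell$. We establish three properties of these sets.

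**(i) If $w(q,u)\le\tau$, then $Y_0$ is the whole cube.** Let $S^*$ be the leading monomial, and fix $m\ge0$. Each $i\in S^*\setminus R_m$ contributes more than $2^{-m/4}$ to the head weight, so $|S^*\setminus R_m|\le\tau2^{m/4}$.

Let $U$ be a monomial of $q_{R_m,S^*\cap R_m}$. Then the disjoint union $U\cup(S^*\cap R_m)$ is a monomial of $q$. By the choice of $S^*$, the score of $U$ is at most that of $S^*\setminus R_m$. Every variable scores between $1$ and $2$, so
$$|U|\le2\,|S^*\setminus R_m|\le\Delta_m.$$
Hence $S^*$ is $0$-admissible. Since $q_{R_0,S^*}$ is a nonzero constant, (i) follows.

**(ii) For every $\ell\ge0$ we have $\mathbf E[\mu(Y_\ell)]\le\exp(14\,\Delta_{\ell+1}2^{-\ell/3})\cdot\mathbf E[\mu(Y_{\ell+1})]$.** Let $A=R_\ell\setminus R_{\ell+1}$. We first check that $Y_\ell\subseteq(Y_{\ell+1})^A$.

Suppose $S$ is $\ell$-admissible and $q_{R_\ell,S}(x)\ne0$. The set $S'=S\cap R_{\ell+1}$ is $(\ell+1)$-admissible, and
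$$q_{R_{\ell+1},S'}(y)=\sum_{U\subseteq A}y^U\,q_{R_\ell,\,S'\cup U}(y).$$
Fix the coordinates of $y$ outside $A$ to agree with $x$. The result is a multilinear polynomial in $y_A$ whose coefficient at $U=S\cap A$ is nonzero. It is therefore nonzero at some point, and so $x\in(Y_{\ell+1})^A$.

Now condition on $R_{\ell+1},R_{\ell+2},\ldots$, which fixes $Y_{\ell+1}$. The set $A$ contains no element of $R_{\ell+1}$. It contains each other coordinate independently with probability
$$\frac{2^{-\ell-1}}{1-2^{-\ell-1}}\le2^{-\ell}.$$
Applying Lemma 2 to $Y_{\ell+1}$ with $\delta=2^{-\ell}$, and then averaging over the conditioning, gives (ii).

**(iii) For every $\ell\geq 0$ we have $\mathbf E[\mu(Y_\ell)]\le\mu(\mathrm{supp}(q))+n2^{-\ell}$.** The set $R_\ell$ is empty except with probability at most $n2^{-\ell}$. When it is empty, $Y_\ell\subseteq\mathrm{supp}(q_{\emptyset,\emptyset})=\mathrm{supp}(q)$.

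To finish, note that
$$\sum_{\ell\ge0}14\,\Delta_{\ell+1}2^{-\ell/3}=\frac{28\cdot2^{1/4}}{1-2^{-1/12}}\,\tau\le600\,\tau.$$
So (i), (ii) and (iii) give, for every $\ell$,
$$\Pr[w(q,u)\le\tau]\le\mathbf E[\mu(Y_0)]\le e^{600\tau}\big(\mu(\mathrm{supp}(q))+n2^{-\ell}\big).$$
Letting $\ell\to\infty$ proves the claim. $\square$

*Proof of Lemma 6.* We use the tensor power trick. Let $Q$ be the product of $N$ copies of $q$ on disjoint sets of variables, so that $\mu(\mathrm{supp}(Q))=\mu(\mathrm{supp}(q))^N$. The monomials of $Q$ are exactly the unions of one monomial from each copy, and scores are additive. Hence the head weight of $Q$ is a sum of $N$ independent copies of $w(q,u)$.

Fix $\gamma>0$ and let $\tau=N(\mathrm{irr}(q)+\gamma)$. By the law of large numbers, for all large $N$ the head weight of $Q$ is at most $\tau$ with probability at least $1/2$. Claim 7 then gives
$$\mu(\mathrm{supp}(q))^N\ge\tfrac12\exp\big(-600N(\mathrm{irr}(q)+\gamma)\big).$$
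Take $N$-th roots, let $N\to\infty$, and then let $\gamma\to0$. $\square$

## 2.4 Combining the densities: Proof of Theorem 1

Fix $j\ge0$. If we set the variables outside $R_j$ to $0$ and choose those in $R_j$ uniformly, we obtain a sample from $\mu_{2^{-j-1}}$. The polynomial $q_j$ is nonzero because $q(0)\neq 0$. By Lemma 6 and Jensen's inequality,
$$\Pr_{x\sim\mu_{2^{-j-1}}}[q(x)\ne0]=\mathbf E\big[\mu(\mathrm{supp}(q_j))\big]\ge\exp\big(-600\,\mathbf E[\mathrm{irr}(q_j)]\big).$$
Multiplying over all $j\ge0$ and applying Lemma 1 gives the lower bound $\exp(-600\cdot13\,d)=e^{-7800d}$. $\square$

**Remark.** Theorem 1, and with it Theorem 2, holds over every field $K$ of characteristic zero. Apply to the coefficients of $q$ a $\mathbb Q$-linear map $K\to\mathbb Q$ that is nonzero at $q(0)$. The resulting rational polynomial is nonzero at $0$, has no larger degree, and has support contained in $\mathrm{supp}(q)$.

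# 3 Degree lower bounds for OR and parity

## 3.1 Proof of Theorem 2

The upper bound is recalled in Appendix B. For the lower bound, let $\mathbf p$ be an $\epsilon$-error probabilistic polynomial of degree at most $d$ for $\mathrm{OR}_n$, and put $L=\ln(1/\epsilon)$.

Suppose first that $n\ge4L$, and let $J=\lfloor\log(n/(2L))\rfloor\ge1$. For $1\le j\le J$, the all-zero input has probability at most $\exp(-n2^{-j})\le\epsilon^2$ under $\mu_{2^{-j}}$. For a polynomial $q$, define
$$\alpha(q)=\frac1J\sum_{j=1}^J\ \Pr_{x\sim\mu_{2^{-j}}}[q(x)\ne0].$$

Let $\mathbf q=1-\mathbf p$. Every $x\ne0$ satisfies $\Pr[\mathbf q(x)\ne0]\le\epsilon$, so $\mathbf E[\alpha(\mathbf q)]\le\epsilon+\epsilon^2$. Also $\Pr[\mathbf q(0)\ne0]\ge1-\epsilon$. Hence some outcome $q$ of $\mathbf q$ has $q(0)\ne0$ and
$$\alpha(q)\le\frac{\epsilon+\epsilon^2}{1-\epsilon}\le2\epsilon.$$
By Theorem 1 and the AM–GM inequality,
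$$e^{-Cd}\le\prod_{j=1}^J\ \Pr_{x\sim\mu_{2^{-j}}}[q(x)\ne0]\le(2\epsilon)^J.$$
Since $\epsilon\le1/3$, we have $\ln\frac1{2\epsilon}\ge L/3$. Since $n\ge4L$, we have $J\ge\frac14\log(n/L)$. Therefore
$$d\ge\frac{L\log(n/L)}{12\,C},$$
which has the required order.

Now suppose that $n<4L$. The expression in Theorem 2 is at most $2n$, so it is enough to show that $d=\Omega(n)$. For $n\ge5$ put $\epsilon'=e^{-n/4}\in(\epsilon,1/3]$. Then $\mathbf p$ also has error at most $\epsilon'$, and the first case gives $d=\Omega(n)$. For $n\le4$ it suffices that $d\ge1$. This holds because a random constant cannot equal each of $0$ and $1$ with probability at least $2/3$. $\square$

## 3.2 Proof of Theorem 3

Write $\chi=\chi_{[n]}$ and $d=\deg p$. The theorem is clear for constant $p$, so assume $1\le d\le\sqrt n/10$. Let $B=\mathrm{supp}(p^2-1)$ be the set where $p$ is not $\pm1$. Let $f$ equal $p$ outside $B$ and $0$ on $B$. Then
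$$\Pr_x[p(x)=\chi(x)]=\tfrac12\big(1-\mu(B)+\mathbf E[\chi f]\big),$$
so it suffices to show that $\mathbf E[\chi f]\le\mu(B)$. We do this by expressing $\mathbf E[\chi f]$ through the trace of an operator whose rank is small compared with $|B|$.

Let $k=\lfloor(n-d-1)/2\rfloor$, and define $M:V_k\to V_k$ by $Mv=\Pi_k(\chi fv)$. Since $|f|\le1$, the operator norm of $M$ is at most $1$. In the basis of characters, every diagonal entry of $M$ equals $\mathbf E[\chi f]$. Hence
$$2^n\nu_k\,\mathbf E[\chi f]=\mathrm{tr}(M)\le\mathrm{rank}(M).\tag{4}$$

The kernel of $M$ contains the following two subspaces of $V_k$.

- The functions $v\in V_k$ that vanish on $B$. For these, $fv=pv\in V_{k+d}$. So $\chi fv$ involves only characters of degree at least $n-k-d>k$, and $Mv=0$. This subspace has codimension $h_B(k)$ in $V_k$.
- The space $(p^2-1)V_{k-2d}$. Its members vanish outside $B$, so $fv=0$. By Lemma 3 it has dimension $h_B(k-2d)$.

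These two subspaces meet only in $0$. Applying Lemma 3 to $p^2-1$, which has degree at most $2d$, we get
$$\mathrm{rank}(M)\le h_B(k)-h_B(k-2d)\le(\nu_{k+2d}-\nu_{k-2d})\,|B|\le\frac{4d}{\sqrt n}\,|B|\le0.4\,|B|.$$
Here we used the bound $2^{-n}\binom ni\le1/\sqrt n$.

The same bound controls $\nu_k$. The quantity $1-2\nu_k$ is a sum of $n-2k-1\le d+1\le2d$ terms of the form $2^{-n}\binom ni$. Thus $\nu_k\ge\frac12-d/\sqrt n\ge0.4$. Substituting both estimates into (4) gives $\mathbf E[\chi f]\le\mu(B)$. $\square$

# A Background Facts

**Fact 8.** *If $P$ and $Q$ are the orthogonal projections onto subspaces $E$ and $F$, then $\dim(E\cap F)\le\mathrm{tr}(PQ)\le\mathrm{rank}(PQ)$.*

*Proof.* We have $\mathrm{tr}(PQ)=\mathrm{tr}(PQP)$. The symmetric operator $PQP$ has all its eigenvalues in $[0,1]$. It acts as the identity on $E\cap F$, and its rank is at most that of $PQ$. $\square$

**Fact 9.** *Let $q$ be a nonzero multilinear polynomial of degree at most $d$, and let $x$ be a point of the cube. Then $q(x\oplus S)\ne0$ for some $S$ with $|S|\le d$.*

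*Proof.* Substituting $1-y_i$ for a variable $y_i$ preserves the degree, so we may assume $x=0$. Let $S$ be a monomial of $q$ that is minimal under inclusion. Then $|S|\le d$, and $q(0\oplus S)$ equals the coefficient of $S$. $\square$

**Fact 10.** *A finite union of supports of real polynomials of degree at most $d$ is the support of one real polynomial of degree at most $d$.*

*Proof.* Take a linear combination of the polynomials with independent Gaussian coefficients. It vanishes outside the union, and with probability $1$ it is nonzero at each of the finitely many points of the union. For an empty union, take the zero polynomial. $\square$

# B The Upper Bound in Theorem 2

For completeness we include a construction, following [BRS91, Tar93, BHMS18]. Let $r=\lceil\log(1/\epsilon)\rceil\le n$. For each integer $j$ with $r<2^j<2n$, draw $4r$ independent random sets $B_{j,1},\ldots,B_{j,4r}$. Each contains every coordinate independently with probability $2^{-j}$. Put
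$$\mathbf p(x)=1-\prod_{k=1}^r\Big(1-\frac{x_1+\cdots+x_n}k\Big)\cdot\prod_j\prod_{m=1}^{4r}\Big(1-\sum_{i\in B_{j,m}}x_i\Big).$$
This polynomial has degree $O(r\log(2n/r))$, and it is always correct on inputs of Hamming weight at most $r$.

Suppose $x$ has weight $h>r$, and choose $j$ with $2^{j-1}<h\le2^j$. Each set $B_{j,m}$ contains exactly one nonzero coordinate of $x$ with probability
$$h\,2^{-j}(1-2^{-j})^{h-1}\ge\frac1{2e},$$
and in that case $\mathbf p(x)=1$. The error probability is therefore at most $(1-\frac1{2e})^{4r}\le2^{-r}\le\epsilon$. $\square$
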